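\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\HH}{{\rm H}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\VV}{{\mathcal V}^d}
\newcommand{\NL}{{\mathcal N}^{d,n}_{\lambda,U}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\dd}{{\rm d}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Ann}{Ann}

\begin{document}
\title{Hodge loci of hypersurfaces and polynomial periods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\addtocounter{section}{-1}

\section{Introduction}

\subsection{Foreword}
By the theorem of Noether and Lefschetz, a smooth surface of degree
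$d\geq4$ in $\PP^3$ has to be special in order to carry a curve which is
not cut out on it by another surface. Green and Voisin found that the
least special of these surfaces are those with the simplest curves. For
$d\geq 5$ the largest component of the Noether--Lefschetz locus consists
of the surfaces containing a line, and the next one of the surfaces
containing a conic \cite{Gre,V1,V2}.

Otwinowska \cite{O2} proved that this picture persists asymptotically in
any dimension, in any ambient variety, and even for classes with complex
coefficients: \emph{if a vanishing class on a hypersurface of large degree
keeps its Hodge level along a family of small codimension, then it comes
from subvarieties of small degree}.

We give a short proof of her theorem. It rests on the observation that
\emph{all the periods of such a class are polynomial functions on a
suitable affine space of hypersurfaces}. The class then has no monodromy
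on that space, so it comes from the base locus.

\subsection{Statement of the main theorem}
Throughout, $Y$ is a connected smooth complex projective variety,
$\dim Y=N+1$, and $\OO(1)$ is a very ample line bundle on $Y$. We write
$\VV\subset\HH^0(Y,\OO(d))$ for the open set of sections $F$ which define
a smooth hypersurface $X_F$. Subvarieties are closed and reduced, and may
be reducible. Coefficients are complex unless otherwise indicated.

\subsubsection{Vanishing cohomology and subvarieties}
Cup product gives an orthogonal decomposition of rational Hodge structures
$$\HH^N(X_F)=\HH^N(X_F)_\ev\oplus\HH^N(Y)|_{X_F},$$
which is preserved by flat transport. The first summand is the vanishing
cohomology. If $W\subset X_F$ has pure dimension $N/2$, we project the
classes of its irreducible components to $\HH^N(X_F)_\ev$ and call $H(W)$
the span of these projections.

\subsubsection{Hodge loci}
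Let $\lambda_F\in F^n\HH^N(X_F)_\ev$, where $F^\bullet$ is the Hodge
filtration. On a simply connected open neighbourhood $U\subset\VV$ of $F$,
flat transport gives classes $\lambda_G$, $G\in U$. The Hodge locus of
$\lambda$ is the analytic set
$$\NL=\{G\in U\mid\lambda_G\in F^n\HH^N(X_G)\}.$$
Its codimension is always understood at the point $F$. (This is implicit in
\cite[2.2.2]{O2}, where $F$ is replaced by a general point of the locus.)

\subsubsection{Statement}

\begin{theorem}\label{main}
For every $\varepsilon>0$ there is a constant $C$, depending only on $Y$,
$\OO(1)$ and $\varepsilon$, with the following property. Let
$n\in\{1,\dots,N\}$, $b\geq1$ and $d\geq Cb$ be integers, let $F\in\VV$,
and let $\lambda_F\in F^n\HH^N(X_F)_\ev$ be a nonzero class such that
$$\codim(\NL,U)\leq b\,\frac{d^n}{n!}.$$
Then
\begin{enumerate}
\item $N=2n$, and
\item $\lambda_F\in H(W)$ for some subvariety $W\subset X_F$ of pure
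dimension $n$ and of degree less than $(1+\varepsilon)b$.
\end{enumerate}
\end{theorem}

The main theorem of \cite{O2} is the case where $n\leq N/2$ and
$d\geq Cb^a$, with $a=2^{h^0(Y,\OO(1))-1}$. The range $n>N/2$ and the
linear bound on $d$ are both left there as conjectures (after
Th\'eor\`eme~1, and in 0.3.4). The application to the Hodge conjecture
improves accordingly.

\begin{cor}
Suppose that $N=2n$ and that the Hodge classes in $\HH^{2n}(Y,\QQ)$ are
algebraic. For $d\geq C$, every Hodge class in $\HH^{2n}(X_F,\QQ)$ whose
Hodge locus has codimension at most $\lfloor d/C\rfloor\,d^n/n!$ is
algebraic.
\end{cor}

Indeed, the generators of $H(W)$ are then rational algebraic classes, and a
rational class in their complex span lies in their rational span.

\medskip

The proof in \cite{O2}, which continues \cite{O1}, starts by constructing
a possibly non-reduced scheme of dimension $n$ from the infinitesimal
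variation of Hodge structure. It bounds the regularity of the reduced
scheme $W$ and of an auxiliary ideal, and shows by a separate argument that
$W\subset X_F$. It concludes with the theorem, proved in \cite{O3}, that the
monodromy of the hypersurfaces containing $W$ is irreducible on
$H(W)^\perp$. That theorem was later reproved and sharpened by
Otwinowska--Saito \cite{OS} and Di~Gennaro--Franco \cite{DGF}. None of these
four steps is needed here.

\subsection{Structure of the proof}

\subsubsection{Local study}
At a general point $G$ of the Hodge locus we consider the space $I_G$ of
forms of degree $e$, a fixed fraction of $d$, which annihilate the periods
of $\lambda_G$ with a pole of order $n+1$. Counting dimensions shows that
its zero locus $V_G$ is small (Propositions~\ref{algebra}
and~\ref{base}). By Leibniz's rule and induction, the $r$-th power of an
element of $I_G$ annihilates the periods with a pole of order $n+r$
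(Proposition~\ref{powers}).

\subsubsection{Global study}
We deform $G$ to $G+A$, with $A$ in the \emph{square} of the ideal
generated by $I_G$. Each derivative in the direction $A$ raises the order
of the pole by one and puts two elements of $I_G$ in the numerator. So the
Taylor series of every period terminates, and $\lambda_G$ is invariant
under monodromy (Proposition~\ref{invariant}). Away from $V_G$ the total
space of the family is an affine bundle over $Y$. The invariant cycle
theorem then shows that $\lambda_G$ is supported on $V_G\cap X_G$, up to a
class from $Y$ (Proposition~\ref{support}).

\subsubsection{Remark}
The local study owes its method to earlier work. The space $I_G$ is a graded
piece of the ideal $E_0$ of \cite{O2}, which goes back to Green and Voisin.
Proposition~\ref{algebra} is a form of \cite[Lemme~1]{O1} and of the
comparison of socle degrees in \cite[\S6]{O2}. Proposition~\ref{powers} is a
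variant of \cite[Proposition~3]{O2}. Its inductive step is modelled on
\cite[Proposition~1 and Lemme~8]{O2}, which develop an idea of \cite{V2}.

In the global study, Taylor expansion was used in
\cite[Proposition~5]{O2} to make certain periods vanish. The invariant
cycle theorem was used in \cite{DGF} to find the invariant classes of a
linear system with base locus.

The new points are to work with $I_G$ itself instead of a radical ideal, to
obtain invariance from polynomiality, and to bound only the degree of the
part of $V_G$ lying in $X_G$. No result of the papers just cited is
assumed. Beyond basic algebraic geometry and topology, the case $n\leq N/2$
uses only Griffiths' residues and Deligne's invariant cycle theorem,
recalled in~\ref{periods} and~\ref{topology}.

\section{Algebraic invariants of Hodge loci}

From now on the hypotheses of Theorem~\ref{main} are in force. We may assume
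$\varepsilon\leq1$.

\subsection{Notation and constants}
Embed $Y$ in $\PP^M$ by $\OO(1)$. Let $S=\bigoplus S_i$ be its homogeneous
coordinate ring, a quotient of $R=\CC[x_0,\dots,x_M]$, and put
$K_i=\HH^0(Y,\Omega_Y^{N+1}(i))$. Fix $m\geq1$ such that $Y$ is cut out by
forms of degree $m$, the twisted tangent sheaf ${\mathcal T}_Y(m-1)$ is
globally generated, $K_m\neq0$, and
$$S_i=\HH^0(Y,\OO(i)),\qquad K_{i+1}=S_1K_i\qquad\text{for all }i\geq m.$$
Define the integers $c_0=(N+2)^M\dim K_m$ and $c=c_0(M+4)^N+1$, and put
$$\kappa=b\,\frac{d^n}{n!},\qquad e=\Big\lfloor\frac{d}{M+3}\Big\rfloor.$$
We take $C$ so large that $d\geq Cb$ implies, for all $n\in\{1,\dots,N\}$,
\begin{gather}
e\geq(N+2)m,\qquad e-cb\geq\frac{d}{M+4},\label{num1}\\
(d-cb)^n-2^{n+1}n!\,M\,(cb)^n>\frac{d^n}{1+\varepsilon}.\label{num2}
\end{gather}
In particular $m\leq e\leq d/5$ and $(1+\varepsilon)b\leq cb<e$.

\subsection{Reminders on periods}\label{periods}
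For $G\in\VV$, $k\geq1$ and $\omega\in K_{kd}$, the quotient $\omega/G^k$
is a holomorphic form of top degree on $Y\setminus X_G$. The following facts
hold once $d$ exceeds a constant depending on $Y$ and $\OO(1)$, which we
ensure by enlarging $C$; see \cite{Gri} or \cite[\S6.1]{V3}.

The residue $\res(\omega/G^k)$ depends holomorphically on $G$ and lies in
$F^{N+1-k}\HH^N(X_G)_\ev$. As $k$ and $\omega$ vary, the residues span
$\HH^N(X_G)_\ev$. Let $\Gamma$ be the tube over a cycle with complex
coefficients which is Poincar\'e dual to $\lambda_F$. After shrinking $U$,
the cycle $\Gamma$ avoids $X_G$ for all $G\in U$, and with a suitable
normalisation
\begin{equation}\label{tube}
\lambda_G\smile\res\frac{\omega}{G^k}=\int_\Gamma\frac{\omega}{G^k}.
\end{equation}

In an integral over $\Gamma$, the words ``for all $\omega$'' will mean for
all $\omega\in K_i$, where $i$ is chosen so that the integrand has degree
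zero. Since $F^n$ is orthogonal to $F^{N+1-n}$, we have
\begin{equation}\label{hodge}
\int_\Gamma\frac{\omega}{G^n}=0\qquad\text{for all $G\in\NL$ and all $\omega$.}
\end{equation}

\subsection{The linear system $I_G$}
Let $T$ be the set of points where the reduced analytic set $\NL$ is smooth
of codimension at most $\kappa$. It is a complex manifold whose closure
contains $F$. For $G\in T$, let $\Theta_G\subset S_d$ be the tangent space
to $T$, so that $\codim\Theta_G\leq\kappa$. Put
$$I_G=\Big\{P\in S_e\ \Big|\ \int_\Gamma\frac{P\omega}{G^{n+1}}=0
\text{ for all }\omega\Big\}.$$
This is the kernel of a matrix which is holomorphic in $G$. We replace $T$ by
the dense open subset where the rank is locally constant. The spaces $I_G$
then form a holomorphic vector bundle on $T$.

Let $V_G\subset Y$ be the zero locus of $I_G$, and let $W_G$ be the union,
possibly empty, of the $n$-dimensional components of $V_G\cap X_G$.

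\subsection{The ideal of a linear form}
A linear form $\Lambda$ on $S_D$ determines a homogeneous ideal
$\Ann\Lambda\subset S$, given by
$$(\Ann\Lambda)_k=\{P\in S_k\mid\Lambda(PS_{D-k})=0\}.$$
Let $h_\Lambda(k)$ be the codimension of this space in $S_k$. It is the
rank of the pairing $(P,Q)\mapsto\Lambda(PQ)$ on $S_k\times S_{D-k}$. Hence
$h_\Lambda(k)=h_\Lambda(D-k)$ for $0\leq k\leq D$.

\section{Local description of Hodge loci}

The three statements of this section are proved in
Sections~\ref{proofalgebra}, \ref{proofbase} and~\ref{proofpowers}.

\subsection{Hilbert functions}
The first one is purely algebraic.

\begin{prop}\label{algebra}
\begin{enumerate}
\item Let $V\subset Y$ be the zero locus of a subspace of $S_e$ of
codimension at most $c_0\kappa$. Then $\dim V\leq n$, and every subvariety
of $V$ of pure dimension $n$ has degree less than $cb$.
\item Let $\Lambda$ be a linear form on $S_D$, where
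$d+e\leq D\leq(N+2)d$, and suppose that $h_\Lambda(d)\leq\kappa$. Then
$h_\Lambda(e)\leq(N+2)^M\kappa$.
\item Let $\Lambda$ be a linear form on $S_D$, where $D=(n+2)d-2e-m$.
Suppose that $h_\Lambda(d)\leq\kappa$ and that $(\Ann\Lambda)_{d+m}$ has no
base point on $Y$. Then $\Lambda=0$.
\end{enumerate}
\end{prop}

\subsection{The base locus of $I_G$}

\begin{prop}\label{base}
For $G$ in a dense open subset of $T$, we have $\dim V_G\leq n$ and
$\deg W_G<(1+\varepsilon)b$.
\end{prop}

\subsection{The powers of $I_G$}

\begin{prop}\label{powers}
For all $G\in T$, $P\in I_G$ and $r\geq1$, we have
$$\int_\Gamma\frac{P^r\omega}{G^{n+r}}=0\qquad\text{for all }\omega.$$
\end{prop}

\section{Global description of Hodge loci}

\subsection{Notation and reminders from topology}\label{topology}
Fix $G\in T$ as in Proposition~\ref{base}, and write $V=V_G$ and
$Z=V\cap X_G$. Let
$$B=I_G\cdot I_G\cdot S_{d-2e}\subset S_d$$
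be the linear span of the indicated products. Its base locus is $V$, and its
elements vanish to order at least two at each point of $V$. The
hypersurfaces $X_{G+A}$ form a smooth projective family over the Zariski
open set $B^\circ=\{A\in B\mid G+A\in\VV\}$, which contains $0$.

We shall use the global invariant cycle theorem
(\cite[4.1.1]{D1}, \cite[Theorem~4.24]{V3}): \emph{let
$\XX^\circ\to B^\circ$ be a smooth projective morphism of connected smooth
quasi-projective varieties, and let $\overline\XX$ be a smooth projective
compactification of $\XX^\circ$. Then every monodromy invariant cohomology
class on a fibre is the restriction of a class on $\overline\XX$.}

\subsection{The periods are polynomials}

\begin{prop}\label{invariant}
The class $\lambda_G$ is invariant under $\pi_1(B^\circ,0)$.
\end{prop}

\begin{proof}
Let $k\geq1$ and $\omega\in K_{kd}$. For small $A\in B$,
formula~\eqref{tube} and the binomial series give
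\begin{equation}\label{taylor}
\lambda_{G+A}\smile\res\frac{\omega}{(G+A)^k}
=\sum_{j\geq0}\binom{-k}{j}\int_\Gamma\frac{A^j\omega}{G^{k+j}}.
\end{equation}
By polarisation, $A^j$ is a sum of terms $P^{2j}Q$ with $P\in I_G$ and
$Q\in S$. For $j\geq k$, Proposition~\ref{powers} gives
$$\int_\Gamma\frac{P^{2j}Q\,\omega}{G^{k+j}}
=\int_\Gamma\frac{P^{2j}\,(G^{n+j-k}Q\,\omega)}{G^{n+2j}}=0.$$
So \eqref{taylor} is a polynomial in $A$, and it is unchanged by analytic
continuation along any loop $g$ in $B^\circ$. This means that
$g\lambda_G-\lambda_G$ is orthogonal to $\res(\omega/G^k)$. These residues
span $\HH^N(X_G)_\ev$, on which the cup product is nondegenerate. Hence
$g\lambda_G=\lambda_G$.
\end{proof}

\subsection{The support of $\lambda_G$}

\begin{prop}\label{support}
Suppose $2n\leq N$. Then $\lambda_G=\alpha|_{X_G}+\gamma$, where
$\alpha\in\HH^N(Y)$ and $\gamma$ is Poincar\'e dual to a class in the image
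of $\HH_N(Z)\to\HH_N(X_G)$.
\end{prop}

\begin{proof}
Consider the total space
$$\XX=\{(y,A)\in Y\times B\mid(G+A)(y)=0\}.$$
It is smooth. Indeed, at a point of $\XX$ with $y\notin V$ the equation has
a nonzero derivative with respect to $A$. At a point with $y\in V$ we have
$G(y)=0$, and the derivative with respect to $y$ is $\dd G(y)\neq0$. Also
$\XX$ is connected, since it is proper over $B$ with nonempty connected
fibres. Let $\overline\XX$ be a smooth projective compactification of $\XX$.
By Proposition~\ref{invariant} and the invariant cycle theorem, $\lambda_G$
is the restriction to $X_G\times\{0\}$ of a class
$\widetilde\lambda\in\HH^N(\overline\XX)$.

Let $\XX'$ be the part of $\XX$ lying over $Y\setminus V$. The projection
$\XX'\to Y\setminus V$ is a bundle whose fibres are affine hyperplanes of
$B$, so it is a homotopy equivalence. Thus $\widetilde\lambda|_{\XX'}$ is
the pull-back of a class $\alpha'\in\HH^N(Y\setminus V)$, and $\lambda_G$
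agrees with $\alpha'$ on $X_G\setminus Z$.

Since $2\dim V\leq N$, duality gives
$\HH^{N+1}(Y,Y\setminus V)\simeq\HH_{N+1}(V)=0$. So $\alpha'$ extends to a
class $\alpha\in\HH^N(Y)$. The class $\gamma=\lambda_G-\alpha|_{X_G}$
vanishes on $X_G\setminus Z$, and therefore comes from
$\HH^N(X_G,X_G\setminus Z)\simeq\HH_N(Z)$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\subsubsection{The case $2n\leq N$}
By Proposition~\ref{support}, $\lambda_G$ is the projection of $\gamma$ to
the vanishing cohomology. Since $\lambda_G\neq0$, we have $\HH_N(Z)\neq0$.
As $\dim Z\leq n\leq N/2$, this forces $N=2n$, and $\HH_N(Z)$ is spanned by
the fundamental classes of the components of $W_G$. Hence
$$\lambda_G\in H(W_G),\qquad\deg W_G<(1+\varepsilon)b.$$

It remains to specialise to $F$. Choose a sequence of such points $G_i$
tending to $F$. Chow varieties are compact. After passing to a subsequence,
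we may therefore assume that $W_{G_i}$ has components $W_{i,1},\dots,W_{i,s}$
whose number and degrees do not depend on $i$, and that $W_{i,j}$ converges
to an effective $n$-cycle $Z_j$, necessarily supported in $X_F$.

Let $\Omega\subset Y$ be a tubular neighbourhood of $X_F$. For large $i$, flat
transport is given by the isomorphisms
$\HH_N(X_{G_i})\simeq\HH_N(\Omega)\simeq\HH_N(X_F)$. In $\HH_N(\Omega)$ the
integral classes $[W_{i,j}]$ converge to $[Z_j]$, so they are eventually
equal to it. Hence $\lambda_F$ is a linear combination of the projections of
the classes $[Z_j]$. The union $W$ of the supports of the $Z_j$ has degree
less than $(1+\varepsilon)b$, and $\lambda_F\in H(W)$. This case contains the
theorem of \cite{O2}. \qed

\subsubsection{The case $2n>N$}
We show that this case does not occur. Here we use two facts of mixed Hodge
theory. The classes of weight $\leq N$ in $\HH^N(Y\setminus V)$ are those
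which extend to $Y$ \cite[3.2.17]{D1}, and $F^n\HH^N(Z)=0$ if $\dim Z<n$
\cite[8.2.4]{D2}.

The proof of Proposition~\ref{support} used $2n\leq N$ only to extend
$\alpha'$ to $Y$. But $\widetilde\lambda|_{\XX'}$ has weight $\leq N$, and
$\HH^N(Y\setminus V)\to\HH^N(\XX')$ is an isomorphism of mixed Hodge
structures. So $\alpha'$ extends in any case, and we still have
$\lambda_G=\alpha|_{X_G}+\gamma$.

Since $2(N-n)<N$, the Lefschetz hyperplane theorem shows that the class of
$W_G$ in $X_G$ is the restriction of some $\beta\in\HH^{2(N-n)}(Y,\ZZ)$. Then
$\deg W_G=d\int_Y\beta\smile c_1(\OO(1))^{n+1}$ is divisible by $d$. It is
less than $d$, so $W_G$ is empty and $\dim Z<n$.

As $\lambda_G$ is a nonzero vanishing class in $F^n$, there is a class
$\nu\in F^n\HH^N(X_G)_\ev$ with $\lambda_G\smile\overline\nu\neq0$. But
$\nu|_Z=0$, hence $\overline\nu|_Z=0$ and $\gamma\smile\overline\nu=0$. Also
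$\alpha|_{X_G}\smile\overline\nu=0$, because $\overline\nu$ is a vanishing
class. This is a contradiction. \qed

\section{Proof of Proposition~\ref{algebra}}\label{proofalgebra}

\begin{lemma}\label{conditions}
Let $W\subset Y$ be a subvariety of pure dimension $n$ and of degree at
least $\delta$. For $k\geq\delta$, vanishing on $W$ imposes at least
$\delta(k-\delta)^n/n!$ independent conditions on $S_k$.
\end{lemma}

\begin{proof}
In general coordinates, $(x_0:\dots:x_{n+1})$ maps $W$ onto a reduced
hypersurface of $\PP^{n+1}$ whose equation is monic of degree $\deg W$ in
$x_{n+1}$. So the monomials of degree $k$ in $x_0,\dots,x_{n+1}$ in which
$x_{n+1}$ has exponent $i<\delta$ are linearly independent on $W$. There
are $\sum_{i<\delta}\binom{k-i+n}{n}\geq\delta(k-\delta)^n/n!$ of them.
\end{proof}

\subsection{Proof of assertion 1}
Suppose that $V$ contains a subvariety of pure dimension $n$ and of degree at
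least $cb$. By Lemma~\ref{conditions} and \eqref{num1}, the given subspace
has codimension at least
$$cb\,\frac{(e-cb)^n}{n!}\geq\frac{c\,\kappa}{(M+4)^n}>c_0\kappa,$$
a contradiction. It follows that $\dim V\leq n$, because a variety of larger
dimension contains $n$-dimensional subvarieties of arbitrarily large degree.
\qed

\subsection{Proof of assertion 2}
We need only a weak classical form of Macaulay's growth bound, whose proof
we recall. Let $\mathfrak a\subset R$ be the preimage of $\Ann\Lambda$. Fix a
monomial order, and let ${\mathcal M}_k$ be the set of exponents of the
monomials of degree $k$ outside the initial ideal of $\mathfrak a$. It has
$h_\Lambda(k)$ elements. Lowering a positive coordinate of an element of
${\mathcal M}_{k+1}$ by one gives an element of ${\mathcal M}_k$. Therefore
$$(k+1)\,h_\Lambda(k+1)=\sum_{i=0}^M\sum_{u\in{\mathcal M}_{k+1}}u_i
\leq\sum_{i=0}^M\sum_{v\in{\mathcal M}_k}(v_i+1)=(k+M+1)\,h_\Lambda(k).$$
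In other words $h_\Lambda(k)/\binom{k+M}{M}$ is non-increasing. Since
$d\leq D-e\leq(N+2)d$, we obtain
$$h_\Lambda(e)=h_\Lambda(D-e)\leq h_\Lambda(d)\prod_{i=1}^M\frac{D-e+i}{d+i}
\leq(N+2)^M\kappa,$$
as required. \qed

\subsection{Proof of assertion 3}
Again let $\mathfrak a\subset R$ be the preimage of $\Ann\Lambda$. It contains
the equations of degree $m$ of $Y$. We have $d+e\leq D\leq(N+2)d$, so by
assertions~2 and~1 the zero locus of $\mathfrak a_e$ in $\PP^M$ has dimension
at most $n$. The zero locus of $\mathfrak a_{d+m}$ is empty. Hence $M-n$
general elements of $\mathfrak a_e$ and $n+1$ general elements of
$\mathfrak a_{d+m}$ have no common zero in $\PP^M$.

These $M+1$ forms are a regular sequence, so the ideal they generate contains
every form whose degree is at least the sum of their degrees. By
\eqref{num1}, $(M+2)e+(n+2)m\leq(M+3)e\leq d$, and so that sum is
$$(M-n)e+(n+1)(d+m)\leq(n+2)d-2e-m=D.$$
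Thus $\mathfrak a_D=R_D$, which means that $\Lambda=0$. \qed

\section{Proof of Proposition~\ref{base}}\label{proofbase}

\subsection{The dimension of $V_G$}
Let $G\in T$. Differentiating \eqref{hodge} along $T$ gives
$\int_\Gamma A\omega/G^{n+1}=0$ for all $A\in\Theta_G$ and all $\omega$.
Let $(\omega_i)$ be a basis of $K_m$, and define linear forms on
$S_{(n+1)d-m}$ by
$$\Lambda_i(Q)=\int_\Gamma\frac{Q\,\omega_i}{G^{n+1}}.$$
Then $\Theta_G\subset\Ann\Lambda_i$, so $h_{\Lambda_i}(d)\leq\kappa$. As
$K_m$ generates all the $K_j$ with $j\geq m$, we have
$I_G=\bigcap_i(\Ann\Lambda_i)_e$. Assertion~2 of Proposition~\ref{algebra}
gives $\codim I_G\leq c_0\kappa$, and assertion~1 then gives
$$\dim V_G\leq n,\qquad\deg W_G<cb.$$

\subsection{The degree of $W_G$}
It remains to exclude, for general $G$, the finitely many degrees $\delta$
with $(1+\varepsilon)b\leq\delta<cb$. We do so by counting parameters.

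Let ${\mathcal C}_\delta$ be the open subset of the Chow variety which
parametrises the subvarieties $W\subset Y$ of pure dimension $n$ and degree
$\delta$. We claim that
$$\dim{\mathcal C}_\delta\leq(M-n)\binom{\delta+n+1}{n+1}\leq M(2\delta)^{n+1}.$$
It suffices to check this, for each choice of coordinates, on the open set
where $W$ avoids $\{x_0=\dots=x_n=0\}$. For each $i>n$, the projection
$(x_0:\dots:x_n:x_i)$ pushes $W$ forward to a divisor of degree $\delta$ in
$\PP^{n+1}$ whose equation is monic in $x_i$. These $M-n$ equations define a
subset of $\PP^M$ which contains $W$ and is finite over $\PP^n$. So they
determine $W$ up to finitely many choices, which proves the claim.

By Lemma~\ref{conditions} and \eqref{num2}, the elements of $S_d$ which
vanish on some member of ${\mathcal C}_\delta$ lie in an algebraic subset of
codimension at least
$$\delta\,\frac{(d-\delta)^n}{n!}-M(2\delta)^{n+1}
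=\frac{\delta}{n!}\Big((d-\delta)^n-2^{n+1}n!\,M\delta^n\Big)
>\frac{\delta\,d^n}{(1+\varepsilon)\,n!}\geq\kappa.$$
The complement of this subset meets $T$ in a dense open set, on which
$\deg W_G\neq\delta$. \qed

\section{Proof of Proposition~\ref{powers}}\label{proofpowers}

\subsection{Derivatives along $Y$}
Choose $x\in S_1\setminus\{0\}$ and $\xi\in\HH^0(Y,{\mathcal T}_Y(m-1))$. For
a rational section $f$ of $\OO(p)$, $p\in\ZZ$, put
$$\partial f=x^{p+1}\,\xi(f/x^p).$$
The operator $\partial$ raises degrees by $m$ and satisfies Leibniz's rule.
We call it a \emph{derivative along $Y$}.

\begin{lemma}\label{parts}
Derivatives along $Y$ map $S$ to itself. Moreover, for $G\in U$:
\begin{enumerate}
\item $G$ and its derivatives along $Y$ have no common zero on $Y$;
\item if $f$ is regular outside $X_G$ and $\int_\Gamma f\omega=0$ for all
$\omega$, then $\int_\Gamma(\partial f)\,\omega=0$ for all $\omega$.
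\end{enumerate}
\end{lemma}

\begin{proof}
In a local trivialisation of $\OO(1)$ we have
$\partial f=x\,\xi(f)-pf\,\xi(x)$. Hence
$\partial S_p\subset\HH^0(Y,\OO(p+m))=S_{p+m}$ for $p\geq0$. At a point
$y\in X_G$ we get $\partial G(y)\neq0$ by choosing $x(y)\neq0$ and $\xi$
transverse to $X_G$ at $y$. This proves assertion~1.

For $\omega\in K_{-p-m}$, consider the rational $N$-form
$\eta=x^{p+1}\iota_\xi\omega$, where $\iota$ denotes contraction. The form
$fx^{-p}\eta$ is regular outside $X_G$, and
$$\dd(fx^{-p}\eta)=(\partial f)\,\omega+f\omega',
\qquad\text{where }\omega'=x^{-p}\,\dd\eta.$$
Locally $\omega'=(p+1)\,\dd x\wedge\iota_\xi\omega+x\,\dd(\iota_\xi\omega)$,
so $\omega'\in K_{-p}$. Assertion~2 follows from Stokes' formula.
\end{proof}

\subsection{The induction}
The case $r=1$ is the definition of $I_G$. Assume the statement for some
$r\geq1$, at all points of $T$. Let $G\in T$ and $P\in I_G$, and extend $P$ to
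a local holomorphic section of the bundle formed by the spaces $I_G$. Put
$$f=\frac{P^{r+1}}{G^{n+r}}.$$
The induction hypothesis, applied to $P\omega$, shows that
$\int_\Gamma f\omega=0$ for all $\omega$, identically on a neighbourhood of
$G$ in $T$. We must show that $\int_\Gamma f\omega/G=0$ for all $\omega$.

Let $\partial$ be either a derivative along $Y$, or the derivative on $T$ in a
direction $A\in\Theta_G$, in which case $\partial G=A$. In both cases
$\int_\Gamma(\partial f)\,\omega=0$ for all $\omega$, by Lemma~\ref{parts}
or by differentiation under the integral sign. Now
$$\partial f=(r+1)\,\frac{P^r\,\partial P}{G^{n+r}}
-(n+r)\,\frac fG\,\partial G,$$
and by the induction hypothesis the first term contributes nothing to the
integral. We conclude that
\begin{equation}\label{kill}
\int_\Gamma\frac fG\,Q\,\omega=0\qquad\text{for all }\omega
\end{equation}
whenever $Q$ lies in $\Theta_G$ or is a derivative of $G$ along $Y$. We
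already know \eqref{kill} for $Q=G$.

Put $D=(n+2)d-2e-m$ and $j=m+(r-1)(d-e)$, so that $f/G$ has degree
$-(D+j)$. For $\omega_0\in K_j$, consider the linear form
$$\Lambda(Q)=\int_\Gamma\frac fG\,Q\,\omega_0,\qquad Q\in S_D.$$
By \eqref{kill}, $\Ann\Lambda$ contains $\Theta_G$, so
$h_\Lambda(d)\leq\kappa$. It also contains $G$ and its derivatives along $Y$,
so $(\Ann\Lambda)_{d+m}$ has no base point, by Lemma~\ref{parts}.
Assertion~3 of Proposition~\ref{algebra} gives $\Lambda=0$. Since $j\geq m$,
the products $Q\omega_0$ span $K_{D+j}$. This proves the statement for $r+1$.
\qed

\end{document}
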